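\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\h}{\mathcal H}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\pe}{p_{\mathsf E}}

\begin{document}

\title{Sharp thresholds for subgraphs of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a graph on at most $n$ vertices, and let $q(H)$ be the first moment lower bound on the threshold for $G(n,p)$ to contain $H$. The Kahn--Kalai bound says that $q(H)$ is correct up to a factor $O(\log n)$.

We show that $q(H)$ is the sharp threshold for every $H$ with maximum degree $n^{o(1)}$ and density $\omega(\log\log n)$. Neither hypothesis can be weakened. For every $H$ with maximum degree $n^{1-\Omega(1)}$ and density $d$, we reduce the factor $\log n$ to $O((\log n)^{O(1/d)})$.

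The same method determines the threshold of every vertex-transitive spanning graph, and its sharp threshold when the degree tends to infinity. It also gives a short proof of the Johansson--Kahn--Vu theorem on factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=H_n$ be a graph with at least one edge and at most $n$ vertices. We write $H\sub G$ if $G$ has a subgraph isomorphic to $H$, and $p_c(H)$ for the $p$ at which $\Pr(H\sub G(n,p))=1/2$. A function $f=f(n)$ is a \emph{threshold} for $H$ if this probability tends to $1$ for $p=\omega(f)$ and to $0$ for $p=o(f)$. It is a \emph{sharp threshold} if the same limits hold for $p=(1+\eps)f$ and $p=(1-\eps)f$, for each fixed $\eps\in(0,1)$. (For $p\ge1$ we take $G(n,p)=K_n$.)

Johansson, Kahn and Vu \cite{JKV} found the threshold when $H$ is a factor of a fixed strictly balanced graph. Their work was guided by the idea that a subgraph should appear once the evident obstructions are gone. In this paper we confirm that idea for large classes of graphs which are specified by their degrees and density alone.

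We begin with the obstructions that come from expectations. Write $v(J)$ and $|J|$ for the numbers of vertices and edges of a graph $J$, and $N(J,G)$ for the number of copies of $J$ in $G$. Subgraphs $J$ are nonempty and have no isolated vertices. Set
$$
\pe(H)=\max_{J\sub H}N(J,K_n)^{-1/|J|},\qquad
q(H)=\max_{J\sub H}\Big(\frac{N(J,H)}{N(J,K_n)}\Big)^{1/|J|}.
$$
Thus $\pe\le q$. A graph containing $H$ has at least $N(J,H)$ copies of $J$. So, if $J$ attains the second maximum, Markov's inequality gives
\begin{equation}\label{markov}
\Pr(H\sub G(n,p))\le (p/q)^{|J|},
\end{equation}
and in particular $p_c\ge q/2$. Up to a factor $2$, $\pe$ is the expectation threshold that Kahn and Kalai \cite{KK} defined for graphs, and $q$ is the fractional expectation threshold (see \cite{MNSZ,DKP}).

In the other direction, the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP} (see also \cite{PP,MNSZ}) gives
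\begin{equation}\label{KKbound}
p_c(H)=O\big(q(H)\log (2|H|)\big).
\end{equation}
The same statement with $\pe$ in place of $q$ is the ``second'' Kahn--Kalai conjecture. After progress in \cite{DKP,Tran}, a proof was given in \cite{OAI}.

The logarithm in \eqref{KKbound} is needed for perfect matchings, and by \cite{JKV} its cube root is needed for triangle factors. Dubroff \cite{Dub} showed that its square root can be needed even when $H$ is far from spanning. It remains to understand, for a given $H$, how much of the logarithm is really there. In particular one would like to know when the first moment gives the \emph{asymptotic} value of $p_c$, a question emphasized by Zhukovskii \cite{Zhu}.

Our answers are in terms of the maximum degree $\Delta=\Delta(H)$ and the \emph{density}
$$
d=d(H)=\max_{J\sub H}\frac{|J|}{v(J)-1}
$$
(called $d^*(H)$ in \cite{JKV}). A $k$-regular graph has $k/2\le d\le k$.

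Several cases were known. Riordan \cite{R1} used the second moment to prove, under mild side conditions, that $H$ appears once $np^{g}/\Delta^4\to\infty$, where $g$ is the maximum of $|J|/(v(J)-2)$ over $J\sub H$ with $v(J)\ge3$. For arbitrary $k$-regular spanning graphs this meets the first moment bound when $k=\omega(\sqrt{\log n})$. Kahn, Narayanan and Park \cite{KNP} removed the logarithm for the square of a Hamilton cycle, and Spiro \cite{Spiro} put their argument in a general form. Zhukovskii \cite{Zhu} found sharp thresholds for regular graphs of fixed degree under conditions on edge boundaries and automorphisms. For factors of a fixed strictly balanced graph, sharp thresholds follow from Kahn's work on Shamir's problem \cite{Kahn} through the couplings of \cite{R2,Heckel,BHKMP}.

\section{New results}

Our main result says that, once $H$ is not very sparse, both the logarithm and the constant in \eqref{KKbound} disappear for all graphs of subpolynomial degree.

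\begin{theorem}\label{sharp}
If $\Delta(H)=n^{o(1)}$ and $d(H)=\omega(\log\log n)$, then $q(H)$ is a sharp threshold for $H$.
\end{theorem}

The graph may be spanning, and nothing is assumed about balance, expansion or automorphisms. For arbitrary densities and polynomial degrees we have the following.

\begin{theorem}\label{general}
There is an absolute constant $C$ such that, if $n\ge3$, $0<\eta\le1$ and $\Delta(H)\le n^{1-\eta}$, then
$$
p_c(H)\le C\eta^{-1}q(H)(\log n)^{\theta},\qquad\text{where }\ 
\theta=\min\Big\{1,\frac{\log(1/q(H))}{\eta\log n}\Big\}\le\frac{2}{\eta\, d(H)}.
$$
In particular, $p_c(H)=\Theta(q(H))$ if $\Delta(H)\le n^{1-\Omega(1)}$ and $d(H)=\Omega(\log\log n)$.
\end{theorem}

For example, if $\Delta=n^{o(1)}$ and $q=n^{-\alpha}$, the gap is $O((\log n)^{\alpha+o(1)})$. We will see in Section \ref{Examples} that this exponent is attained for $\alpha=1/2,1/3,\ldots$. We will also see that Theorem \ref{sharp} becomes false if $n^{o(1)}$ is replaced by any fixed positive power of $n$, or $\omega(\log\log n)$ by any fixed multiple of $\log\log n$.

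When the degrees are less extreme we can say more: it is enough to pay one logarithm for each connected subgraph. Let $\inj(J,H)$ be the number of embeddings (injective homomorphisms) of $J$ in $H$, and set
$$
\lambda(H)=\max_{J\sub H\text{ connected}}\Big(\frac{\inj(J,H)\log n}{n^{v(J)}}\Big)^{1/|J|}.
$$

\begin{theorem}\label{local}
We have $\Pr(H\sub G(n,p))\to1$ in each of the following cases:

{\rm(a)} $\Delta(H)=O(1)$ and $p=\omega(\lambda(H))$;

{\rm(b)} $d(H)\to\infty$, $\log\Delta(H)=o(d(H))$ and $p=(1+\eps)\lambda(H)$ with $\eps>0$ fixed.
\end{theorem}

If $H$ is an $F$-factor with $F$ fixed and strictly balanced, then
$\lambda(H)=\Theta((n^{1-v(F)}\log n)^{1/|F|})$. So (a) contains the upper bound on the threshold proved in \cite{JKV}. For regular graphs, (b) leads to the following.

\begin{corollary}\label{regular}
If $\log\Delta(H)=o(d(H))$ and $d(H)=\omega(\sqrt{\log\log n})$, then $\pe(H)$ is a sharp threshold for $H$. In particular this holds for every regular graph of degree $\omega(\sqrt{\log\log n})$.
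\end{corollary}

For vertex-transitive graphs we can determine the threshold at every degree. It is the point at which the obstruction of \cite{JKV}, a vertex lying in no copy of some subgraph, disappears.

\begin{theorem}\label{transitive}
If $H$ is vertex-transitive and has $n$ vertices, then
$$
\kappa(H):=\max_{J\sub H\text{ \rm connected}}\big(n^{1-v(J)}\log n\big)^{1/|J|}
$$
is a threshold for $H$. It is a sharp threshold if the degree of $H$ tends to infinity.
\end{theorem}

\begin{corollary}\label{cliques}
If $k=k(n)$ divides $n$ and tends to infinity, then $n^{-2/k}(\log n)^{1/\binom k2}$ is a sharp threshold for a $K_k$-factor.
\end{corollary}

This last result shows that $\sqrt{\log\log n}$ in Corollary \ref{regular} is best possible. Theorems \ref{sharp} and \ref{general} also hold for uniform hypergraphs; see Section \ref{Extensions}. We do not determine the threshold of every graph. For sparse graphs without symmetry, and for graphs of nearly linear maximum degree, our upper and lower bounds can differ.

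\medskip
{\bf Notation and conventions.}
Logarithms are natural unless a base is shown, and ``w.h.p.'' means with probability tending to $1$. In proving asymptotic statements we assume $n$ is large and pass freely to subsequences.

We identify a subgraph of $K_n$ with its edge set. For a set $E$ of edges, $r(E)$ is its \emph{rank}: the number of its vertices minus the number of its components. Thus $r(E)\le|E|$ and $v(E)\le2r(E)$. We write $\nu(E)$ for the probability that a uniformly random copy of $H$ in $K_n$ contains $E$. Finally, $x_+=\max\{x,0\}$.

\section{Outline}

We start from the fragmentation method of Alweiss, Lovett, Wu and Zhang \cite{ALWZ} and of \cite{FKNP}, in the form given by Park and Pham \cite{PP}. The random graph is revealed in $m\approx\log_2|H|$ rounds. After each round we complete it to contain $H$ by borrowing a set $E$ of edges from an independent random copy of $H$. We want to show that the bound on $|E|$ halves in every round.

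To bound the probability that a large $E$ is needed, one adds $E$ to the current round and shows that $E$ can be recovered cheaply from the result. If the rounds have total density $p$, this costs a factor $(m/p)^{|E|}$. So each edge of $E$ pays a logarithm, and the outcome is \eqref{KKbound}.

We will instead put only a few edges of $E$, its \emph{markers}, into the current round. The others go into an initial round of density about $p$, where they pay no logarithm. The markers tell us where to look, and the structure of $H$ limits the possibilities for the rest of $E$. For a triangle factor, one marker per component suffices. A triangle then has weight about $n^{-2}p^{-3}\log n$, which is small as soon as $p$ is well above the threshold of \cite{JKV}.

The difficulty is that the unmarked edges may create new copies of $H$ that avoid the markers. We deal with this by changing the way $E$ is chosen. An edge of the current round is given cost $1$, a borrowed edge is given cost $2$, and we take a copy of least cost. A copy that avoided part of $E$ would then save more than it could lose. This choice and the use of markers are the new ingredients.

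Section \ref{Markers} proves the resulting lemma for general set systems, and Section \ref{Estimates} collects a few inequalities. In Section \ref{Forests} the markers form a spanning forest of $E$, which gives Theorems \ref{sharp} and \ref{general}. In Section \ref{Components} there is one marker per component, which gives Theorem \ref{local}; its consequences are derived in Section \ref{Regular}. Section \ref{Examples} contains the examples and Section \ref{Extensions} treats hypergraphs.

\section{Markers}\label{Markers}

Let $\h$ be a nonempty family of subsets of a finite set $X$, each of size at most $\ell$, where $\ell\ge1$. Set $m=\lfloor\log_2\ell\rfloor+1$. Let $S$ be a random member of $\h$, with any distribution, and let $\nu(E)=\Pr(E\sub S)$. For each $E\sub X$ fix a set $P(E)\sub E$ of markers.

Let $p,\sigma>0$ satisfy $p+m\sigma<1$. For $j\ge1$ define
\begin{equation}\label{delta}
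\delta_j=\max_{\substack{T\in\h,\ Q\sub T\\ |Q|\le4j}}\ \ 
\sum_{\substack{E\sub T,\ |E|=j\\ P(E)\sub Q}}
\nu(E)\Big(\frac{1-p}{p}\Big)^{j}\Big(\frac p\sigma\Big)^{|P(E)|}.
\end{equation}

\begin{lemma}\label{key}
Include each element of $X$ in a random set independently with probability $p+m\sigma$. The probability that this set contains no member of $\h$ is at most $\sum_{j\ge1}\delta_j$.
\end{lemma}

\begin{proof}
Choose disjoint random sets $W_0,\ldots,W_m$, independently of $S$, as follows. Each element of $X$ independently goes into $W_0$ with probability $p$, into each of $W_1,\ldots,W_m$ with probability $\sigma$, and otherwise into none of them. Let $G_i=W_0\cup\cdots\cup W_i$. Then $G_m$ is the random set of the lemma.

For $1\le i\le m$ and $T\in\h$ put
$$
c_i(T)=|T\cap W_i|+2|T\sm G_i|.
$$
Let $T_0=S$, and for $i\geq1$ let $T_i$ minimize $c_i$ among the members of $\h$ contained in $G_i\cup S$. Set $E_i=T_i\sm G_i$, a subset of $S$. Since $T_{i-1}$ is a candidate for $T_i$,
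$$
2|E_i|\le c_i(T_i)\le c_i(T_{i-1})\le2|E_{i-1}|.
$$

Suppose $G_m$ contains no member of $\h$. Then $|E_m|\ge1>2^{-m}\ell$, whereas $|E_0|\le\ell$. For the first $i$ with $|E_i|>2^{-i}\ell$ we therefore have
\begin{equation}\label{range}
2^{-i}\ell<|E_i|\le2^{1-i}\ell\qquad\text{and}\qquad c_i(T_i)\le4|E_i|.
\end{equation}

Fix $i$ and write $W=(W_0,\ldots,W_i)$. Call $E$ \emph{critical for $W$} if there is a $T\in\h$ with $T\sm G_i=E$ and $c_i(T)\le4|E|$ that minimizes $c_i$ among the members of $\h$ contained in $G_i\cup E$. This definition does not involve $S$. When \eqref{range} holds, $E_i$ is a critical set contained in $S$. The intervals in \eqref{range} are disjoint for different $i$, so it is enough to show that, for each $j$,
\begin{equation}\label{goal}
\sum_W\Pr(W)\sum_{\substack{E\text{ critical for }W\\|E|=j}}\nu(E)\le\delta_j.
\end{equation}

Let $E$ be critical for $W$, with $|E|=j$ and $T$ as in the definition, and put $P=P(E)$. Form $W'$ from $W$ by adding $P$ to $W_i$ and $E\sm P$ to $W_0$. Then $G_i'=G_i\cup E$, the pair $(W',E)$ determines $W$, and
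\begin{equation}\label{ratio}
\Pr(W)=\Pr(W')\frac{(1-p-i\sigma)^{j}}{p^{\,j-|P|}\sigma^{|P|}}
\le\Pr(W')\Big(\frac{1-p}p\Big)^j\Big(\frac p\sigma\Big)^{|P|}.
\end{equation}

Among the members of $\h$ contained in $G_i'$ choose one, $T'$, with $|T'\cap W_i'|$ minimum. Ties are broken by a fixed ordering of $\h$, so that $T'$ and $Q:=T'\cap W_i'$ depend only on $W'$. We claim that
\begin{equation}\label{recover}
E\sub T',\qquad P\sub Q,\qquad|Q|\le4j.
\end{equation}
Indeed, both $T$ and $T'$ lie in $G_i\cup E$. The minimality of $T'$ and that of $T$ give, respectively,
\begin{align*}
|T'\cap W_i|+|T'\cap P|&\le|T\cap W_i|+|P|,\\
|T'\cap W_i|+2|T'\cap E|&\ge|T\cap W_i|+2|E|.
\end{align*}
Subtracting, we find $2|E\sm T'|\le|P\sm T'|$. As $P\sub E$, this forces $E\sub T'$, and hence $P\sub Q$. The first inequality also gives $|Q|\le c_i(T)\le4j$. This proves \eqref{recover}.

Now group the terms of \eqref{goal} according to $W'$. By \eqref{delta}, \eqref{ratio} and \eqref{recover}, those with a given $W'$ contribute at most $\Pr(W')\delta_j$. Summing over $W'$ gives \eqref{goal}.
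\end{proof}

From now on $X$ is the edge set of $K_n$, $\h$ is the set of copies of $H$, and $S$ is uniform. Thus $\ell=|H|\le n^2/2$ and $m\le3\log n$.

\section{Estimates}\label{Estimates}

By symmetry,
$$
\nu(E)=\frac{N(E,H)}{N(E,K_n)}=\frac{\inj(E,H)}{n(n-1)\cdots(n-v(E)+1)},
$$
so $\nu(E)\le q^{|E|}$. For connected $J$ define
$$
\hat\nu(J)=(e/n)^{v(J)}\inj(J,H),\qquad\text{and set}\qquad\beta=e^2\Delta/n.
$$
Embedding $J$ along a spanning tree shows that $\inj(J,H)\le n\Delta^{r(J)}$, and so $\hat\nu(J)\le\beta^{r(J)}$. Since $n(n-1)\cdots(n-v+1)\ge(n/e)^v$, a set $E$ with components $J_1,\ldots,J_c$ satisfies
\begin{equation}\label{nu}
\nu(E)\le\prod_{i=1}^c\hat\nu(J_i)\le\beta^{r(E)}.
\end{equation}

A subgraph $J$ attaining $d(H)$ is connected. It has $v(J)\ge2d$, because $|J|\le\binom{v(J)}2$, and hence $|J|/v(J)\ge d-1/2$. Using this $J$ in the definitions, we see that each $y\in\{\pe,q,\lambda,\kappa\}$ satisfies
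\begin{equation}\label{lower}
y\ge n^{-1/(d-1/2)}\ge n^{-2/d}.
\end{equation}
Consequently, if $\Delta=n^{o(1)}$ and $d\to\infty$, then for these $y$ and any fixed $\gamma\in(0,1)$,
\begin{equation}\label{room}
\beta\log n\le y^{(1-\gamma)d}.
\end{equation}

The next inequality lets us sum over all subsets of a given set of edges without losing a constant factor per edge.

\begin{lemma}\label{sum}
For each $\eps\in(0,1)$ there is a $\gamma\in(0,1)$ with the following property. If $y>0$, $z=(1+\eps)y<1$ and $N$ is a positive integer, then
$$
\sum_{j=0}^N\binom Nj\min\{y^j,y^{(1-\gamma)N}\}\Big(\frac{1-z}z\Big)^j\le e^{-\eps N/5}.
$$
\end{lemma}

\begin{proof}
Let $x=\max\{y,\eps/4\}$. Since $y\le x<1$, the minimum is at most $y^jx^{(1-\gamma)N-j}$. By the binomial theorem the sum is then at most
$$
x^{-\gamma N}\Big(x+\frac1{1+\eps}-y\Big)^N\le(4/\eps)^{\gamma N}(1-\eps/4)^N.
$$
It remains to choose $\gamma$ with $(4/\eps)^\gamma\le e^{\eps/20}$.
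\end{proof}

We write $N_r=\lfloor dr\rfloor$, and note that $N_r\ge dr/2$ for $r\ge1$.

\section{Proofs of Theorems \ref{sharp} and \ref{general}}\label{Forests}

In this section $P(E)$ consists of a spanning tree of each component of $E$, so $|P(E)|=r(E)$. Let $T$ be a copy of $H$ and $P\sub T$ a forest with $r$ edges. By the definition of $d$, at most $N_r$ edges of $T$ have both ends in the same component of $P$. Hence
\begin{equation}\label{count}
|\{E\sub T:\ |E|=j,\ P(E)=P\}|\le\binom{N_r}{j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Fix $\eps\in(0,1)$ and take $\gamma$ from Lemma \ref{sum}. We first show that w.h.p. $H\sub G(n,(1+2\eps)q)$. We may assume $(1+2\eps)q<1$. Apply Lemma \ref{key} with $p=(1+\eps)q$ and $\sigma=\eps q/m$, so that $p/\sigma\le2m/\eps$.

Consider the terms of \eqref{delta} with $r(E)=r$. There are none unless $j\le N_r$. In that case the number of choices for $P(E)\sub Q$ is at most $\binom{4j}r\le(4ed)^r$. Also, by \eqref{nu} and \eqref{room},
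$$
\nu(E)\le\min\{q^j,\beta^r\}\le\min\{q^j,q^{(1-\gamma)N_r}\}.
$$
So \eqref{count} and Lemma \ref{sum} give
\begin{align*}
\sum_{j\ge1}\delta_j
&\le\sum_{r\ge1}\Big(\frac{8edm}\eps\Big)^r\sum_{j=0}^{N_r}\binom{N_r}j\min\{q^j,q^{(1-\gamma)N_r}\}\Big(\frac{1-p}p\Big)^j\\
&\le\sum_{r\ge1}\Big(\frac{24e\,d\log n}\eps\,e^{-\eps d/10}\Big)^r .
\end{align*}
This is $o(1)$ because $d=\omega(\log\log n)$.

For the lower bound let $J$ attain $q$. By \eqref{nu} and \eqref{lower},
$$
n^{-2|J|/d}\le q^{|J|}=\nu(J)\le\beta=n^{-1+o(1)}.
$$
Hence $|J|\to\infty$, and \eqref{markov} gives $\Pr(H\sub G(n,(1-\eps)q))\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The upper bound on $\theta$ follows from \eqref{lower}. Set
$$
L=100e^3/\eta,\qquad p=Lqm^\theta,\qquad\sigma=p/m.
$$
Since $m^\theta\le3(\log n)^\theta$, it is enough to prove $p_c\le2p$. We may assume $2p<1$. Then $q<1$ and $\theta>0$; put $k=1/\theta$. By \eqref{lower},
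$$
d\le\frac{2\log n}{\log(1/q)}\le\frac{2k}\eta.
$$

Let $E$ have $j$ edges and rank $r$, and put $h=(kr-j)_+$. We claim that
$$
\nu(E)\le e^{2j}q^{j+h}.
$$
This is clear if $h=0$. If $h>0$ then $k>1$, since $r\le j$. So $q^k=n^{-\eta}\ge\Delta/n$, and \eqref{nu} gives $\nu(E)\le e^{2r}q^{kr}$, as required.

Since $r\le\theta(j+h)$ and $p/L<1/e$, the term of $E$ in \eqref{delta} is at most
$$
e^{2j}(qm^\theta)^{j+h}p^{-j}=(e^2/L)^j(p/L)^h\le(e^2/L)^je^{-h}.
$$
There are at most $2^{4j}$ choices for $P(E)\sub Q$. Given a choice with $r$ edges, the number of possible $E$ is, by \eqref{count} and the inequality $x\le e^{x-1}$, at most
$$
\Big(\frac{edr}j\Big)^j\le\Big(\frac{2e}\eta\Big)^j\Big(\frac{kr}j\Big)^j\le\Big(\frac{2e}\eta\Big)^je^h.
$$
Therefore $\delta_j\le(32e^3/(\eta L))^j=0.32^j$ and $\sum_j\delta_j<1/2$. Lemma \ref{key} now gives $p_c\le p+m\sigma=2p$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{Components}

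Now let $P(E)$ consist of one edge from each component of $E$. For connected $J$ set
$$
w(J)=\hat\nu(J)\Big(\frac{1-p}p\Big)^{|J|}\frac p\sigma.
$$

\begin{lemma}\label{comp}
Let $K>1$ be fixed and $p+m\sigma<1$. Suppose there is a $\xi=o(1)$ such that, for every copy $T$ of $H$ and every edge $f\in T$,
\begin{equation}\label{xi}
\sum_{\substack{J\sub T\text{ \rm connected}\\ f\in J}}w(J)K^{|J|}\le\xi.
\end{equation}
Then w.h.p. $H\sub G(n,p+m\sigma)$.
\end{lemma}

\begin{proof}
By \eqref{nu}, the term of $E$ in \eqref{delta} is at most the product of $w(J)$ over the components $J$ of $E$. To specify $E$, we choose a nonempty subset of $Q$ and a component through each of its edges. Hence
$$
\delta_j\le K^{-j}\big((1+\xi)^{4j}-1\big)\le4j\xi\,(e^{4\xi}/K)^j.
$$
So $\sum_j\delta_j=O(\xi)$, and Lemma \ref{key} applies.
\end{proof}

We use two facts to verify \eqref{xi}. First, by the definition of $\lambda$,
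\begin{equation}\label{lam}
\hat\nu(J)\le e^{2r(J)}\lambda^{|J|}/\log n.
\end{equation}
Second, in a graph of maximum degree at most $D$, a given vertex lies in at most $(4D)^r$ connected sets of $r+1$ vertices. (There are at most $4^r$ rooted plane trees with $r$ edges, and each has at most $D^r$ embeddings with a given root.)

\medskip
\emph{Proof of} (a). It is enough to find $H$ in $G(n,2p)$, and we may assume $2p<1$. Take $\sigma=p/m$ and $K=2$. The second fact, applied to the line graph of $T$, shows that $f$ lies in at most $(8\Delta)^j$ connected subgraphs with $j$ edges. By \eqref{lam}, the left side of \eqref{xi} is at most
$$
3\sum_{j\ge1}(16e^2\Delta\lambda/p)^j=o(1).
$$

\emph{Proof of} (b). If $d/\log n\to\infty$, then $\lambda\ge1-o(1)$ by \eqref{lower}, and there is nothing to prove. So we may assume $d=O(\log n)$, which gives $\Delta=n^{o(1)}$.

Fix $\eps\in(0,1)$ and take $\gamma$ from Lemma \ref{sum}. It is enough to find $H$ at density $(1+4\eps)\lambda$, which we may assume is less than $1$. Set
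$$
K=1+\eps,\qquad z=K\lambda,\qquad p=Kz,\qquad\sigma=\eps\lambda/m.
$$
Then $p+m\sigma\le(1+4\eps)\lambda$, $p/\sigma\le12\eps^{-1}\log n$ and $K(1-p)/p\le(1-z)/z$.

A connected $J$ of rank $r$ has $\hat\nu(J)\le\beta^r\le(\beta\log n)^r/\log n$. With \eqref{room} and \eqref{lam}, this gives
$$
\hat\nu(J)\le\frac{e^{2r}}{\log n}\min\{\lambda^{|J|},\lambda^{(1-\gamma)N_r}\}.
$$
If $f\in J\sub T$, there are at most $(4\Delta)^r$ choices for the vertex set of $J$, and each spans at most $N_r$ edges of $T$. By Lemma \ref{sum}, the left side of \eqref{xi} is at most
$$
\frac{12}\eps\sum_{r\ge1}\big(4e^2\Delta\,e^{-\eps d/10}\big)^r=o(1).
$$
In both cases Lemma \ref{comp} completes the proof.\qed

\section{Regular and transitive graphs}\label{Regular}

For the upper bounds in this section with $d\to\infty$, we may again assume $d=O(\log n)$, so that $\Delta=n^{o(1)}$. (If $d/\log n\to\infty$, the claimed threshold tends to $1$ by \eqref{lower}.) By Theorem \ref{local}(b), it is then enough to prove $\lambda\le(1+o(1))y$, where $y\le 1$ is $\pe$ or $\kappa$ as appropriate.

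Let $J\sub H$ be connected, with $j$ edges and $v=r+1$ vertices. If $j\le dr/2$, then \eqref{room} with $\gamma=1/2$ gives
$$
n^{-v}\inj(J,H)\log n\le(\beta\log n)^r\le y^{dr/2}\le y^j.
$$
So in bounding $\lambda$ we need only consider $J$ with
\begin{equation}\label{dense}
j>dr/2.
\end{equation}

\begin{proof}[Proof of Corollary \ref{regular}]
We bound $\inj(J,H)$ by the packing argument of \cite{DKP,Tran}. Take a largest collection of vertex-disjoint copies of $J$ in $H$, say $b$ of them. Every copy of $J$ in $H$ meets one of these, so $\inj(J,H)\le bv^2\Delta^r$. The definition of $\pe$, applied to their union, gives $1\le(n^v\pe^j)^b/b!$, and so $b\le en^v\pe^j$. Since $v^2\le4^r$, we obtain from \eqref{dense}
$$
\big(n^{-v}\inj(J,H)\log n\big)^{1/j}\le(4e\Delta)^{2/d}(\log n)^{1/j}\,\pe.
$$
Now \eqref{dense} and $j\le r(r+1)/2$ give $r>d-1$. Hence $j>d(d-1)/2=\omega(\log\log n)$, and the right side is $(1+o(1))\pe$.

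For the lower bound let $J$ attain $\pe$. If $|J|$ were bounded we would have $\pe=n^{-\Omega(1)}$, contrary to \eqref{lower}. So $|J|\to\infty$, and at density $(1-\eps)\pe$ the expected number of copies of $J$ is $(1-\eps)^{|J|}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transitive}]
Let $H$ have degree $k$. For connected $J$ as above, $\inj(J,H)\le nk^r$, so
$$
\big(n^{-v}\inj(J,H)\log n\big)^{1/j}\le k^{r/j}\kappa.
$$
If $k$ is bounded, this gives $\lambda=O(\kappa)$ and Theorem \ref{local}(a) applies. If $k\to\infty$, then $d\ge k/2$, and under \eqref{dense} we have $k^{r/j}\le k^{4/k}=1+o(1)$. This proves the upper bounds.

For the lower bounds, let $J$ attain $\kappa$, and keep the notation $j,r$. If $k\to\infty$ then $j\to\infty$, by \eqref{lower} as before. So it is enough to show that w.h.p. $G=G(n,p)$ has no copy of $H$ when $p\le(1-\eps)\kappa$ and
$$
\mu:=n^rp^j=(p/\kappa)^j\log n=o(\log n).
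$$
Fix a vertex $u$ of $J$. Call a vertex of $G$ \emph{covered} if it is the image of $u$ under some embedding of $J$ in $G$. Since $H$ is spanning and vertex-transitive, $H\sub G$ implies that all vertices are covered.

A given vertex is covered with probability at most $\mu$. If $j\ge2\eps^{-1}\log\log n$, then $\mu\le1/\log n$ and we are done. Otherwise $r\le j=O(\log\log n)$, and $p\le(n^{-1}\log n)^{1/j}=o(1)$. Fix a set $U$ of $\lfloor n^{1/3}\rfloor$ vertices. The expected number of embeddings that send both $u$ and another vertex into $U$ is at most $r|U|^2\mu/n=o(1)$. So w.h.p. there are none.

Let $t$ be the degree of $u$ in $J$, and let $Y$ count the embeddings of $J-u$ (with any isolated vertices retained) in $G-U$. The expectation of $Yp^t$ is at most $\mu$, so w.h.p. $Yp^t\le(\log n)/10$. Condition on such a value of $G-U$. For $x\in U$, Harris's inequality shows that, with probability at least
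$$
(1-p^t)^Y\ge e^{-2Yp^t}\ge n^{-1/5},
$$
none of these embeddings extends to $J$ by sending $u$ to $x$. These events are independent for different $x\in U$. Hence w.h.p. some vertex of $U$ is not covered.
\end{proof}

For a $K_k$-factor, the maximum defining $\kappa$ is attained by a clique. For large $n$ the quantity $n^{-2/v}(\log n)^{1/\binom v2}$ increases with $v\ge2$, and Corollary \ref{cliques} follows. Here $d=k/2$ and every $E\sub H$ has $r(E)\ge|E|/d$. So if $k\to\infty$ and $k=O(\sqrt{\log\log n})$, then \eqref{nu} gives
$$
\pe\le q\le\beta^{2/k}=(1+o(1))n^{-2/k},
$$
and $p_c/q$ stays bounded away from $1$. This shows that the density condition in Corollary \ref{regular} cannot be weakened.

\section{Examples}\label{Examples}

Both of our examples are bipartite, and we estimate $q$ for them as follows.

\begin{lemma}\label{bip}
Let $H$ be bipartite with sides $A$ and $B$, and let $v(H)=o(n)$. Suppose that, for each $i\ge1$, any $i$ vertices of $A$ have at most $ny^i$ common neighbors. Then $q(H)\le(1+o(1))y$.
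\end{lemma}

\begin{proof}
Let $J\sub H$ be connected. To embed $J$, first choose which of its two sides goes to $A$, and then choose the images of that side. After this, a vertex of degree $i$ on the other side has at most $ny^i$ possible images. So
$$
\inj(J,H)\le2(|A|/n)\,n^{v(J)}y^{|J|}\le n^{v(J)}y^{|J|}.
$$
Multiplying over components, the last bound holds for all $J\sub H$. Since $v(J)\le2|J|$, we get $\nu(J)\le(1-v(H)/n)^{-2|J|}y^{|J|}$.
\end{proof}

{\bf The density and the exponent.}
This example is a variant of Dubroff's \cite{Dub}, which corresponds to $k=2$, and the lower bound follows his argument. Let $2\le k=O(\log\log n)$ and $s=\lfloor n^{1/(k\log\log n)}\rfloor$. Let $H$ be the incidence graph between an $s$-set $A$ and the family $B$ of its $k$-subsets. Then $\Delta\le n^{1/\log\log n}$ and $d\ge k/2$.

Any $i\le k$ points of $A$ have at most $s^{k-i}\le n^{1-i/k}$ common neighbors, and larger sets have none. Lemma \ref{bip} and the bound $q\ge n^{-v(H)/|H|}$ give
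$$
q=(1+o(1))n^{-1/k}.
$$

Let $np^k=(\log s)/4$, and fix an injection of $A$ into the vertex set of $G(n,p)$. A given $k$-subset of the image has a common neighbor outside the image with probability at most $1-(1-p^k)^n\le1-s^{-1/2}$. If the injection extends to $H$, these $\binom sk$ events occur disjointly. So the van den Berg--Kesten inequality \cite{BK} gives
$$
\Pr(H\sub G(n,p))\le n^s\exp\Big(-\binom sks^{-1/2}\Big)=o(1),
$$
since $s$ exceeds every fixed power of $\log n$. Thus
$$
p_c/q\ge(1-o(1))\Big(\frac{\log n}{4k\log\log n}\Big)^{1/k}.
$$
For fixed $k$, Theorem \ref{general} with $\eta=1-1/\log\log n$ gives $p_c/q=O((\log n)^{1/k})$. So its exponent is exactly right for these graphs. For $k=\lfloor C\log\log n\rfloor$, with any constant $C>0$, we get $p_c/q\ge e^{1/C}-o(1)$. So the density condition in Theorem \ref{sharp} cannot be weakened.

\medskip
{\bf The maximum degree.}
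Fix $\gamma\in(0,1)$, and let $a=\lfloor\gamma\log_2n\rfloor$ and $b=\lfloor\log_2n\rfloor-a$. Let $A$ consist of $a$ disjoint pairs and $b$ further vertices. For each of the $2^a$ ways to pick one vertex from every pair, let $B$ have a vertex joined to the picked vertices and to the $b$ further ones. Then $\Delta\le n^\gamma$ and $d=\Omega(\log n)$. Any $i$ vertices of $A$ have at most $2^{a+b-i}\le n2^{-i}$ common neighbors, so $q\le1/2+o(1)$.

Let $p=(1+\gamma/10)/2$ and fix an injection of $A$. For it to extend to $H$, at least $2^a$ outside vertices must be joined to all $b$ further vertices and to some vertex of each pair. The number of such vertices is binomial, with mean at most
$$
np^b(2p-p^2)^a\le2^{a+1}e^{(a+1)/10}\,0.8^a=o(2^a).
$$
So it reaches $2^a$ with probability at most $\exp(-2^a)$. There are only $n^{O(\log n)}$ injections, and hence $p_c/q\ge1+\gamma/10-o(1)$. Thus the degree condition in Theorem \ref{sharp} cannot be weakened either.

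\section{Extensions}\label{Extensions}

Theorems \ref{sharp} and \ref{general} hold for $u$-uniform hypergraphs with $u$ fixed, the constant $C$ now depending on $u$. Here $\Delta$ is the largest number of neighbors of a vertex, and $q$, $d$ and $r(E)$ are defined as before. Lemma \ref{key} and \eqref{nu} are unchanged, and $m=O(\log n)$. The remaining changes are these.

We take $P(E)$ to be a minimal subset of $E$ whose components have the same vertex sets as those of $E$. Then $|P(E)|\le r(E)$, and \eqref{count} holds with $r=r(P)$. In the proof of Theorem \ref{sharp} we now count subsets of $Q$ of size at most $r$. Their number is still at most $(4ed)^r$.

In place of \eqref{lower} we use $q\ge n^{-v/(d(v-1))}\ge n^{-2/d}$, where $v$ is the number of vertices of a subhypergraph attaining $d$. Since $d\to\infty$ forces $v\to\infty$, this again gives \eqref{room} for $y=q$.

In Theorem \ref{general}, the case $\theta=1$ is the theorem of \cite{FKNP}. When $\theta<1$ we have $q^k=n^{-\eta}$, and the proof goes through using $r\le(u-1)j$, with $e^{2uj}$ in place of $e^{2j}$ and $L=100e^{2u+1}/\eta$.

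\end{document}
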